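\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Minimum energy configurations on a toric lattice and the golden ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider particles on a toric grid that repel each other through the potential $e^{-td}$, where $d$ is the Lee distance. If the range $1/t$ is large compared to the spacing of the particles, then the part of the energy that depends on the configuration carries a logarithmic factor. We determine the minimum of this factor up to a bounded error: the coefficient of the logarithm is $1/(60\sqrt5\log\ph)$, where $\ph$ is the golden ratio. At density $1/F_k$ the Fibonacci lattice attains this value for all $t$ at once, so it is optimal up to such an error for every completely monotone potential. We also prove crystallization: around most particles, and at all but a bounded range of aspect ratios, every optimal configuration is close to the lattice $\Z[\ph]$. The same bound gives the exact constant in Roth's theorem on the $L_2$-discrepancy in the plane, and it proves the conjectured optimality of Fibonacci lattices for the periodic $L_2$-discrepancy up to an additive constant.
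\end{abstract}

\section{Introduction}

A configuration of $m$ particles on the toric grid $\Z_{n_1}\times\Z_{n_2}$, which has $n=n_1n_2$ sites, is a subset $X$ of size $m$. Its density is $\rho=m/n$, and its energy for a potential $f$ is
\[
E_f(X)=\sum_{a,b\in X,\ a\ne b}f(d(a,b)),
\]
where $d$ is the Lee distance, i.e.\ the length of a shortest path in the grid. Minimizing $E_f$ is a quadratic assignment problem.

Bouman, Draisma and Van Leeuwaarden \cite{BDL} proved that checkerboards are optimal at density $1/2$ on many grids. Zhang \cite{Zha} recently extended this to all even grids, and treated density $1/3$. Brosch and de Klerk \cite{BdK} computed a semidefinite programming bound for $f(d)=1/d$, listed the cases in which it is sharp, and asked for proofs that cover whole families of lattices. Their list contains lattices of density $1/2$, $1/3$, $1/5$, $1/8$, $1/13$, $1/21$ and $1/34$. Up to symmetry these are the first \emph{Fibonacci lattices}
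\[
\Phi_k=\{(x,y)\colon F_{k-1}x+y\equiv0 \bmod F_k\},\qquad F_1=F_2=1,\quad F_{k+1}=F_k+F_{k-1}.
\]

The same lattices are conjectured to minimize the periodic $L_2$-discrepancy and other tensor product energies \cite{HO,BNR}. This has been verified by computer for the discrepancy of up to $13$ points \cite{HO}, and proved for classes of potentials for $3$ and $5$ points \cite{Nag,BNR}. For large $k$ the energy of $\Phi_k$ is known precisely \cite{Bor,HN}, but the published lower bounds match it only in order of magnitude. They go back to Roth's theorem \cite{Roth} that $N$ points in the square have $L_2$-discrepancy at least $c\sqrt{\log N}$. The best asymptotic constant $c$ was known to lie between $0.0515$ \cite{HL} and $0.1761$ \cite{BTY}.

In this paper we prove the matching lower bound. Throughout we write
\[
\ph=\frac{1+\sqrt5}{2},\qquad \kappa=\frac{1}{60\sqrt5\,\log\ph}=0.015489\ldots
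\]
Completely monotone potentials are mixtures of the exponentials $e^{-td}$, and for these we study
\begin{equation}\label{eq:W}
W_t(X)=\frac1n\sum_{a,b\in X}e^{-td(a,b)}-\rho^2\sum_{a\in\Z_{n_1}\times\Z_{n_2}}e^{-td(0,a)}.
\end{equation}
This is the energy per site, up to a term that does not depend on $X$. Our first main result, Theorem \ref{thm:energy}, says that on large grids of suitable side lengths
\[
\min_X W_t(X)=4t^2\Big(\kappa\log\frac{\rho}{t^2}+O(1)\Big)\qquad\text{for }\rho\le t\le\sqrt\rho,
\]
and that for $\rho=1/F_k$ the lattice $\Phi_k$ is within $O(t^2)$ of the minimum for every $t$. Our second main result, Theorem \ref{thm:crystal}, says that the golden ratio is forced: a configuration that comes within $O(t^2)$ of the minimum is locally close to the lattice $\Z[\ph]$. An error term cannot be avoided in a statement about all potentials, see Remark \ref{rem:notexact}. We do not prove exact optimality of $\Phi_k$ for any given potential.

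In Section \ref{sec:bounds} we prove the underlying bound for point sets in a rectangle. The relaxations in \cite{BDL,BdK} only see pairs of points, whereas this bound uses the maximal empty boxes of the configuration. As in Roth's proof we test the discrepancy against an orthogonal system, but our system depends on the points. The way in which maximal empty boxes succeed each other is familiar from veering triangulations \cite{Gue}, and logarithmic weights for empty boxes were used by Bukh and Chao \cite{BC}. In Section \ref{sec:grid} we transfer the bound to the toric grid, by expanding the potential in boxes as in \cite{Zha}, and we compare it with the Fibonacci lattices. Finally, in Section \ref{sec:disc} we show that the best constant in Roth's theorem is $\sqrt\kappa=0.124455\ldots$

The letters $C$ and $c$ denote positive constants, which are absolute unless a dependence is indicated.

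\section{Bounds for point sets in a rectangle}\label{sec:bounds}

Let $\lambda\ge1$, and let $X$ consist of $N$ points $z=(x_z,y_z)$ in $Q=[0,1]\times[0,\lambda]$. We set
\[
D(x,y)=\big|X\cap([0,x]\times[0,y])\big|-xy,\qquad
\cD(X)=\min_{g_1,g_2}\frac1\lambda\int_Q\big(D(x,y)-g_1(x)-g_2(y)\big)^2.
\]

\begin{thm}\label{thm:bound}
There is an absolute constant $C_0$ such that, for all $\lambda$ and $X$,
\[
\Xi(X):=\cD(X)-\kappa\Big(3-\frac{2N}{\lambda}\Big)\log\lambda+C_0\Big(1+\frac N\lambda\Big)\ \ge\ 0.
\]
\end{thm}

\begin{defn}
A \emph{golden lattice} is a lattice $\{(s\xi,\bar\xi/(s\sqrt5))\colon\xi\in\Z[\ph]\}$ with $s>0$, where the bar denotes Galois conjugation. These lattices have density one, and the family is closed under reflection in the axes. Let $z\in X$, $\eta>0$ and $\delta>0$, and apply the map $(x,y)\mapsto(\eta(x-x_z),(y-y_z)/\eta)$. We call $X$ \emph{$\delta$-crystalline at $(z,\eta)$} if the image of $Q$ contains the square $[-1/\delta,1/\delta]^2$ and, for some golden lattice, every point of the image of $X$ in this square is within $\delta$ of the lattice, and every lattice point in the square is within $\delta$ of the image of $X$.
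\end{defn}

\begin{thm}\label{thm:stable}
For every $\delta>0$ we have
\[
\sum_{z\in X}\int_1^\lambda \mathbf 1\big[X\text{ is not $\delta$-crystalline at }(z,\eta)\big]\,\frac{d\eta}{\eta}\ \le\ C(\delta)\,\big(N+\lambda\,\Xi(X)\big).
\]
\end{thm}

The quantity $\cD$ is continuous in the positions of the points. After a small perturbation, and after halving $\delta$, we may therefore assume that the points lie in the interior of $Q$, and that no two of them share a coordinate.

\subsection{A bound from empty boxes}

Fix $z\in X$. For $0<\tau<y_z$, remove from $(0,1)$ the $x$-coordinates of all points with height in $(y_z-\tau,y_z)$. The component that contains $x_z$ is called the \emph{gap} of $z$. It shrinks at finitely many values of $\tau$. A maximal interval $(\eta,\eta')$ of values of $\tau$ on which the gap is constant is a \emph{step}, and the successive steps form the \emph{downward chain} of $z$. The upward chain is defined in the same way, with $0<\tau<\lambda-y_z$. Thus there are $2N$ chains.

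For a step we let $a$ and $b$ be the distances from $x_z$ to the two ends of the gap. With $A=\ph^3/\sqrt5$ we put
\[
w=a+b,\qquad u=1-\frac{\eta}{\eta'},\qquad M=\frac{w\eta'}{A},\qquad P=\ph^3\,\frac{ab}{w^2},\qquad U=\ph^2u,\qquad Z=\frac{1-(1-u)^3}{1-\ph^{-3}}.
\]
The normalization is such that $M=P=U=Z=1$ for the steps of a golden lattice. For these steps $u$ and $\min(a,b)/w$ are equal to $p_0:=\ph^{-2}$.

Steps also arise from horizontal lines. Given a height $y$, let $d(y)=\min(y,\lambda-y)$. Subdivide $(0,1)$ by inserting the $x$-coordinates of the points with $|y_z-y|<d(y)$, in order of increasing $|y_z-y|$. Then $x_z$ splits the gap of $z$ for $\tau=2|y_z-y|$, in the chain that points towards the line. So each step occurs for an interval of heights $y$ of length $(\eta'-\eta)/2$. We write $V(y)$ for the sum of the cubes of the lengths of the intervals in the final subdivision.

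\begin{lem}\label{lem:test}
With $G=1/(120\sqrt5)=\frac12\kappa\log\ph$ and $\sigma=\sqrt5/\ph^2=1-\ph^{-4}$ we have
\[
\lambda\cD(X)\ \ge\ G\sum_{\text{steps}}M^3P\big(\sigma Z+(1-\sigma)U^3\big)+\frac{\sqrt5}{6\ph^6}\int_0^\lambda d(y)^2V(y)\,dy .
\]
\end{lem}

\begin{proof}
Let $\psi$ be a continuous, piecewise polynomial function that vanishes on $X$ and on the boundary of $Q$. Then $\psi_{xy}$ is orthogonal to all functions of one variable, and $\int_QD\psi_{xy}=\sum_{z\in X}\psi(z)-\int_Q\psi=-\int_Q\psi$. Expanding $\int_Q(D-g_1-g_2+\psi_{xy})^2\ge0$ gives
\begin{equation}\label{eq:dual}
\lambda\cD(X)\ge2\int_Q\psi-\int_Q\psi_{xy}^2 .
\end{equation}

For an interval $I=(x_1,x_2)$, let $B_I(x)=(x-x_1)(x_2-x)$ on $I$ and zero elsewhere. For a step $s$, let $T_s$ be the tent function on its gap with value $ab$ at $x_z$. If the step splits $I$ into $I'$ and $I''$, then $B_I=T_s+B_{I'}+B_{I''}$. We have
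\[
2\int T_s=\int (T_s')^2=abw,\qquad 2\int B_I=\int (B_I')^2=|I|^3/3 .
\]
For fixed $y$, the derivatives of the $T_s$ that occur at height $y$ and of the $B_I$ of the final subdivision are mutually orthogonal.

Put $k=\sqrt5/(16\ph^3)$, so that $1-16k=2/\ph^3$ and $1+16k=4/\ph^2$. With $\tau=2|y_z-y|$ we define
\[
\psi(x,y)=\sum_{s\text{ at height }y}g_s(\tau)\,T_s(x)+4k\,d(y)^2\sum_{I\text{ final}}B_I(x),\qquad
g_s(\tau)=k\tau^2+\frac{1+16k}{16}(\tau-\eta)(\eta'-\tau).
\]
The second summands of the $g_s$ contribute continuous bumps, whose supports have no point of $X$ in their interior. The remaining part of $\psi$ equals $\int_0^{2d(y)}2k\tau\sum_IB_I(x)\,d\tau$, where $I$ runs over the intervals cut out by the points within distance $\tau/2$ of the line. This is continuous, and it vanishes on $X$ and on the boundary. So \eqref{eq:dual} applies.

By orthogonality, a step contributes
\[
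\frac{abw}{2}\int_\eta^{\eta'}\big(g_s-4(g_s')^2\big)\,d\tau
=abw\Big(\frac{k(1-16k)}{6}(\eta'^3-\eta^3)+\frac{(1+16k)^2}{384}(\eta'-\eta)^3\Big).
\]
Since $abw\,\eta'^3=M^3P\ph^6/(5\sqrt5)$ and $1-\ph^{-3}=2\ph^{-2}$, this is $GM^3P(\sigma Z+(1-\sigma)U^3)$. The final intervals contribute $\frac43k(1-16k)\int d^2V$.
\end{proof}

We next show that the steps cannot all be small, because they have to produce a certain amount of entropy. Let $H(p)=-p\log p-(1-p)\log(1-p)$ and $P(p)=\ph^3p(1-p)$. The following inequality is a variant of one by Tops{\o}e \cite{Top}.

\begin{lem}\label{lem:H}
With $\alpha=\ph/\sqrt5$ we have $H(p)\le\alpha^{-1}\log\ph\cdot P(p)^\alpha$ for $0<p<1$.
\end{lem}

\begin{proof}
Let $v=(1-2p)^2$, so that $P=\ph^3(1-v)/4$ and $H=\log2-\sum_{j\ge1}v^j/(2j(2j-1))$. Then $H/(1-v)=\sum_{j\ge0}r_jv^j$ with $r_j=\int_0^1x^{2j}/(1+x)\,dx$, and hence
\[
\frac{d\log H}{d\log P}=\frac{\sum_{j\ge0}v^j/(2(2j+1))}{\sum_{j\ge0}r_jv^j}.
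\]
The numbers $(2j+1)r_j=\int_0^1(1+x^{1/(2j+1)})^{-1}dx$ decrease. So the ratios of corresponding coefficients increase, and the quotient increases with $v$. Thus $\log H$ is a concave function of $\log P$. The lemma is the tangent inequality at $p_0$, where $H=\alpha^{-1}\log\ph$, $H'=\log\ph$ and $P=P'=1$.
\end{proof}

We call a step \emph{active} if $\eta'>1$ and $w>1/\lambda$. The active steps of a chain are consecutive.

\begin{lem}\label{lem:entropy}
\[
\frac{\log\ph}{2}\sum_{\text{active steps}}MUP^\alpha\ \ge\ -\frac12\int_0^\lambda\log\big(V(y)+\lambda^{-2}\big)\,dy-N .
\]
\end{lem}

\begin{proof}
Give a subdivision of $(0,1)$ the weight $-\sum_I|I|\log\max(|I|,1/\lambda)$. At height $y$ the weight starts at zero. By Jensen's inequality it ends at a value of at least $-\frac12\log(V(y)+\lambda^{-2})$. A split increases the weight by an amount between $0$ and $wH(a/w)$, and does not change it if $w\le1/\lambda$.

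Let $j(y)$ be the number of points within distance $1/2$ of the line. These points are inserted first, and together they add at most $\log(1+j(y))\le j(y)$ to the weight. This accounts for all steps with $\eta'\le1$, and $\int j(y)\,dy\le N$. After integration over $y$, an active step adds at most $\frac12(\eta'-\eta)wH(a/w)$, which is at most $\frac12\log\ph\cdot MUP^\alpha$ by Lemma \ref{lem:H}.
\end{proof}

\subsection{Reducing the bound to single boxes}

We will subtract $3\kappa$ times the inequality of Lemma \ref{lem:entropy} from that of Lemma \ref{lem:test}. The resulting sum cannot be bounded sharply step by step, so we first rearrange a small part of it. Let
\[
\eps=\frac{\ph/\log\ph-(3\alpha-1)/2-3\ph^2/2+3\ph/4}{2\ph^2+2\ph-1/4}=0.007720\ldots,
\]
a value that is explained by \eqref{eq:tangent} below, and put
\[
\alpha'=\frac{\alpha-\eps}{1-\eps},\qquad \Gamma(u)=\frac{(\sigma-\eps)Z+(1-\sigma)U^3}{1-\eps}.
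\]
For an active step let $\omega_3=abw$ and $\omega_1=ab/w$. Let $\omega_3^+$ and $\omega_1^+$ be the same quantities for the next active step of the chain, or zero if there is none. We define the \emph{cost} of the step as
\[
K=(1-\eps)\big(M^3P\Gamma-3MUP^{\alpha'}\big)+\eps\ph^5\Big(\frac{M^3}{2}\cdot\frac{\omega_3-\omega_3^+}{w^3}-3M\cdot\frac{\omega_1-\omega_1^+}{w}\Big).
\]

\begin{lem}\label{lem:cost}
$\displaystyle\lambda\cD(X)\ge G\sum_{\text{active steps}}K+3\kappa\lambda\log\lambda-C(\lambda+N)$.
\end{lem}

\begin{proof}
By the inequality of the arithmetic and geometric means, $P^\alpha\le(1-\eps)P^{\alpha'}+\eps P$. Furthermore
\[
M^3PZ=\frac{\ph^5}{2A^3}\,\omega_3\,(\eta'^3-\eta^3),\qquad MUP=\frac{\ph^5}{A}\,\omega_1\,(\eta'-\eta).
\]
Along a chain, $abw$ and $ab/w$ decrease. Summation by parts therefore gives
\[
\sum_{\text{steps}}abw\,(\eta'^3-\eta^3)\ge\sum_{\text{active}}\eta'^3(\omega_3-\omega_3^+),\qquad
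\sum_{\text{active}}\omega_1(\eta'-\eta)\le\sum_{\text{active}}\eta'(\omega_1-\omega_1^+).
\]
Hence
\[
\sum_{\text{steps}}M^3P\big(\sigma Z+(1-\sigma)U^3\big)-3\sum_{\text{active}}MUP^\alpha\ \ge\ \sum_{\text{active}}K.
\]
Since $3G=3\kappa\cdot\frac12\log\ph$, Lemmas \ref{lem:test} and \ref{lem:entropy} now give
\[
\lambda\cD(X)\ge G\sum_{\text{active}}K+\int_0^\lambda\Big(\frac{\sqrt5}{6\ph^6}d^2V-\frac{3\kappa}{2}\log(V+\lambda^{-2})\Big)dy-3\kappa N .
\]
With $v=d^2(V+\lambda^{-2})$ the integrand is at least $cv-\frac{3\kappa}2\log v+3\kappa\log d-C\ge3\kappa\log d-C$. Finally, $\int_0^\lambda\log d(y)\,dy=\lambda\log\lambda-O(\lambda)$.
\end{proof}

Consider a step of the downward chain of $z$ that is not the last step of this chain. It ends because a point $z'$ at height $y_z-\eta'$ lies in the gap. The upward chain of $z'$ then has a step with the same gap and the same $\eta'$, and we call the two steps \emph{partners}. They share a maximal empty \emph{box} of width $w$ and height $\eta'$, which has $z$ on its top side and $z'$ on its bottom side.

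Let $x_z$ and $x_{z'}$ cut the gap into parts of lengths $pw$, $rw$ and $p'w$, from left to right, so $r=1-p-p'$. For the step of the left point we have $P=P(p)$, and the next gap has length $(1-p')w$. If the next step is active, then
\begin{equation}\label{eq:diffs}
\frac{\omega_3-\omega_3^+}{w^3}=pp'(1+r),\qquad \frac{\omega_1-\omega_1^+}{w}=\frac{p^2p'}{1-p'}.
\end{equation}
For the step of the right point, $p$ and $p'$ change roles. We denote the values of $u$ for these two steps by $u$ and $u'$. They describe where the points on the vertical sides of the box lie: one is the relative distance from the bottom to the lower of these points, and the other is the relative distance from the top to the higher one.

We call a step \emph{exceptional} if it is the first or the last active step of its chain, or the partner of such a step. There are at most $8N$ exceptional steps. The other active steps are \emph{regular}. They come in pairs of partners, and we also call the box of such a pair regular.

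Every active step has
\begin{equation}\label{eq:crude}
K\ge-C.
\end{equation}
To see this, we use that
\begin{equation}\label{eq:cubic}
xM^3-3yM\ge-2y^{3/2}x^{-1/2}\qquad(x,y,M>0).
\end{equation}
The first bracket of $K$ is thus at least $-2P^{(3\alpha'-1)/2}\,Y(u)$, where $Y=U^{3/2}\Gamma^{-1/2}$ is bounded. For the second bracket, \eqref{eq:diffs} shows that $0\le(\omega_1-\omega_1^+)/w\le(\omega_3-\omega_3^+)/w^3\le1$, and this also holds for the last active step.

\subsection{The inequality for one box}

Let
\[
\ell(x)=\frac{-\log(1-x)}{\log\ph},\qquad \xi(p)=\frac{\ph^5p^{7/2}}{(1-p)^2}\quad(0\le p\le1/2),
\]
and extend $\xi$ to $[1/2,1]$ by its tangent at $1/2$. Then $\xi$ is convex and continuously differentiable. The functions $\ell$, $\xi$, $P$ and $Y$ all equal $1$ at $p_0$, and
\[
\ell'(p_0)=\frac{\ph}{\log\ph},\qquad \xi'(p_0)=\frac72\ph^2+2\ph,\qquad P'(p_0)=1,\qquad Y'(p_0)=\frac32\ph^2-\frac{3(\ph-\eps)}{4(1-\eps)} .
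\]
We set
\[
\beta=\frac{Y'(p_0)}{\ell'(p_0)}=0.80594\ldots,\quad
\nu=\frac{3\alpha'-1}{2(1-\beta)}=3.0000\ldots,\quad
\mu=\frac{\eps}{(1-\eps)(1-\beta)}=0.04009\ldots,
\]
and $\theta=(1-\eps)\beta$, so that $1-\theta=(1-\eps)(1-\beta)(1+\mu)$. The definition of $\eps$ is equivalent to $(1-\eps)\big(\frac12(3\alpha'-1)+Y'(p_0)\big)+\eps\xi'(p_0)=\ell'(p_0)$, that is, to
\begin{equation}\label{eq:tangent}
\nu+\mu\,\xi'(p_0)=(1+\mu)\,\ell'(p_0).
\end{equation}

For a regular box, whose steps have costs $K$ and $K'$, we define
\[
S=K+K'+2\Theta,\qquad \Theta=(1-\theta)\big(\ell(p)+\ell(p')\big)+\theta\big(\ell(u)+\ell(u')\big).
\]
We call the box \emph{$\delta$-golden} if $|M-1|<\delta$ and each of $p,p',u,u'$ is within $\delta$ of $p_0$.

\begin{prop}\label{prop:box}
Every regular box has $S\ge0$. If the box is not $\delta$-golden, then $S\ge c(\delta)\,\Theta$.
\end{prop}

We reduce this to two inequalities in one variable.

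\begin{lem}\label{lem:u}
$Y(u)\le\ell(u)^\beta$ for $0<u<1$.
\end{lem}

\begin{proof}
The function $\Gamma(u)$ is a positive multiple of $u\,q(u)$, where $q(u)=1-u+ku^2$ and $k=\frac13+\frac{2}{3(\sigma-\eps)}=1.12\ldots$ Up to an additive constant,
\[
\log Y-\beta\log\ell=(1-\beta)\log u-\tfrac12\log q(u)-\beta\log\int_0^1\frac{dv}{1-uv}.
\]
The integral is a mixture of log-convex functions of $u$, so it is log-convex. The function $q$ is log-convex too, because $qq''-(q')^2=2k-1+2ku-2k^2u^2$ is concave and is positive at $0$ and at $1$. So $\log Y-\beta\log\ell$ is concave. It vanishes at $p_0$, and so does its derivative, by the choice of $\beta$.
\end{proof}

\begin{lem}\label{lem:p}
$P(p)^\nu+\mu\,\xi(p)\le(1+\mu)\,\ell(p)$ for $0<p<1$, with equality only for $p=p_0$.
\end{lem}

\begin{proof}
We use \eqref{eq:tangent} and the bounds $2.99<\nu<3.01$ and $\mu<0.0402$.

Let $p\le0.29$. Then $\ell(p)\ge(p+p^2/2)/\log\ph$ and $P^\nu\le P^{2.99}$. Both $P^{2.99}/(p+p^2/2)$ and $\xi/(p+p^2/2)$ increase on this range. For the first function this holds because its logarithmic derivative is $1.99/p-2.99/(1-p)-1/(2+p)>0$. At $p=0.29$ we have $P^{2.99}+\mu\xi<0.665+0.012$, while $(p+p^2/2)/\log\ph>0.689$.

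Let $p\ge0.71$. Then $P^\nu+\mu\xi\le1+\mu\,\xi(1)<2.03$, since $\xi(1)=\frac{13}2\xi(\frac12)<25.5$, while $\ell(p)>2.5$.

On $[0.29,0.71]$ we show that $(1+\mu)\ell-P^\nu-\mu\xi$ is strictly convex. This suffices, as it has a double zero at $p_0$ by \eqref{eq:tangent}. We have $\ell''=1/((1-p)^2\log\ph)$ and
\begin{align*}
-(P^\nu)''&=\nu\ph^6P^{\nu-2}\big((4\nu-2)p(1-p)-(\nu-1)\big),\\
(1-p)^2\xi''&=\ph^5\Big(\frac{35}{4}p^{3/2}+\frac{14p^{5/2}}{1-p}+\frac{6p^{7/2}}{(1-p)^2}\Big)\qquad(p<1/2).
\end{align*}
The first expression is positive on the whole interval, where $p(1-p)\ge0.2059$. The second one increases with $p$. There are three cases.
\begin{itemize}
\item On $[0.29,p_0]$ we have $(1-p)^2\xi''<51.6$. So $\mu\xi''<\ell''$, because $0.0402\cdot51.6<2.075<1/\log\ph$.
\item On $[p_0,1/2)$ we have $P\ge1$ and $p(1-p)\ge\ph^{-3}$, so $-(P^\nu)''>2.99\cdot17.9\cdot0.36>19$. On the other hand $\mu\xi''<0.0402\cdot451<19$.
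\item On $(1/2,0.71]$ we have $\xi''=0$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
By \eqref{eq:diffs}, the second summands of $K$ and $K'$ add up to
\[
\eps\ph^5pp'\big((1+r)M^3-3\varsigma M\big),\qquad \varsigma=\frac{p}{1-p'}+\frac{p'}{1-p}=2-\frac{r(1+r)}{r+pp'} .
\]
By \eqref{eq:cubic} this is at least $-2\eps\ph^5pp'\varsigma^{3/2}(1+r)^{-1/2}$. For fixed $r$, the product $pp'\varsigma^{3/2}$ increases with $pp'$. So the bound is smallest for $p=p'$, where it equals $-4\eps\,\xi(\frac{p+p'}2)$. We apply \eqref{eq:cubic} to the first summands as well, and obtain $S\ge2(\Theta-R)$ with
\[
R=(1-\eps)\Big(P(p)^{\nu(1-\beta)}Y(u)+P(p')^{\nu(1-\beta)}Y(u')\Big)+2\eps\,\xi\Big(\frac{p+p'}{2}\Big).
\]
Lemma \ref{lem:u} and the inequality of the arithmetic and geometric means give
\begin{equation}\label{eq:young}
P^{\nu(1-\beta)}\,Y(u)\le(1-\beta)P^\nu+\beta\,\ell(u),
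\end{equation}
and convexity gives $2\xi(\frac{p+p'}2)\le\xi(p)+\xi(p')$. With Lemma \ref{lem:p} we get $R\le\Theta$, and hence $S\ge0$.

For the second claim we allow the parameters $p,p',u,u'$ to be zero. Suppose that $R=\Theta>0$. Lemma \ref{lem:p} forces $p,p'\in\{0,p_0\}$, strict convexity of $\xi$ on $[0,1/2]$ forces $p=p'$, and equality in \eqref{eq:young} forces $\ell(u)=\ell(u')=P(p)^\nu$. So all four parameters equal $p_0$. The function $R$ is bounded and continuous, and $R=o(\Theta)$ as $\Theta\to0$. By compactness, $R\le(1-c(\delta'))\Theta$ unless all four parameters are within $\delta'$ of $p_0$. In the remaining case $\Theta$ is bounded, and $S$ is a cubic polynomial in $M$ whose coefficients tend to those of $2(M-1)^2(M+2)$ as $\delta'\to0$. For small $\delta'<\delta$ it is therefore at least $c(\delta)$ whenever $|M-1|\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
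Let $w^+$ denote the length of the next gap in a chain. For a regular box, $\Theta\log\ph$ is the sum over its two steps of
\[
(1-\theta)\log(w/w^+)+\theta\log(\eta'/\eta).
\]
A regular step is preceded and followed by active steps, so $1\le\eta<\eta'\le\lambda$ and $1/\lambda\le w^+<w\le1$. Over the regular steps of one chain, the sums of $\log(w/w^+)$ and of $\log(\eta'/\eta)$ are thus at most $\log\lambda$ each. We insert this in Lemma \ref{lem:cost}, use \eqref{eq:crude} for the exceptional steps, and recall that $2G=\kappa\log\ph$ and that there are $2N$ chains. For a large enough $C_0$ this gives
\begin{equation}\label{eq:slack}
\lambda\,\Xi(X)\ \ge\ G\sum_{\text{regular boxes}}S+\kappa\theta\sum_{\text{chains}}\Big(\log\lambda-\sum_{\text{regular steps}}\log\frac{\eta'}{\eta}\Big).
\end{equation}
All terms on the right are nonnegative, by Proposition \ref{prop:box}.
\end{proof}

\subsection{Configurations close to the bound}

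\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $\delta'>0$ be small and let $J$ be large. We call a box \emph{good} if it is regular and $\delta'$-golden. A \emph{move} leads from a box to the box of a step that precedes or follows one of its two steps. We call a good box \emph{deep} if all sequences of at most $J$ moves from it meet only steps of good boxes.

We first bound the measure of the pairs $(z,\tau)$, $1\le\tau\le\lambda$, for which the step of the downward chain of $z$ at $\tau$ does not belong to a deep box. By \eqref{eq:slack}, the pairs that lie in no regular step have measure at most $C\lambda\Xi$. By \eqref{eq:slack} and Proposition \ref{prop:box}, the regular boxes that are not good have total $\Theta$ at most $C(\delta')\lambda\Xi$, and this bounds their measure too.

Now split the steps of good boxes into maximal runs along the chains. A run is followed by an exceptional step, or by a step of a regular box that is not good. In the second case $a/w$ and $b/w$ are close to $\ph^{-1}$ and $\ph^{-2}$ in some order, so this box has $\Theta\ge c$. Hence there are at most $C(\delta')(N+\lambda\Xi)$ runs. A good box that is not deep is within $J$ moves of an end of a run, and its measure is bounded. So the total measure is at most $C(\delta',J)(N+\lambda\Xi)$.

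It remains to show that $X$ is $\delta$-crystalline at all other pairs, if $\delta'$ is small and $J$ is large in terms of $\delta$. Suppose not. Take counterexamples with $\delta'\to0$ and $J\to\infty$, rescale them as in the definition, and pass to a subsequence in which the box reached by each fixed sequence of moves converges. Every limit box has area $A$ and $p=p'=u=u'=p_0$.

Map one limit box $B$ to the unit square. After a reflection, its top point is $(\ph^{-2},1)$ and its bottom point is $(\ph^{-1},0)$. The next step of the top point belongs to a box whose side points are the left point and the bottom point of $B$. This is a limit box too, so the distances of these two points from the top side have ratio $1:\ph$. This puts the left point of $B$ at $(0,\ph^{-2})$, and hence the right point at $(1,\ph^{-1})$. The four points thus form a parallelogram with sides
\[
v=(\ph^{-2},\ph^{-1}),\qquad v'=(\ph^{-1},-\ph^{-2})=(\ph v_1,\bar\ph v_2).
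\]
Since $B$ has area $A$, they span a translate $\mathcal G$ of a golden lattice.

Boxes that differ by a move share three of their four points, so $\mathcal G$ is the same for all limit boxes, and it contains the origin. The two boxes that follow $B$ differ by the translation $v$, and the two that precede it differ by $v'$. The moves are determined by a box and its four points, so they commute with translations. Hence every translate of $B$ by a lattice vector is a limit box. In particular, every point of $\mathcal G$ is a limit of points of the configurations. The interior of $B$ contains the closed parallelogram except for its vertices, so the interiors of the translates cover the complement of $\mathcal G$. The approximating boxes are empty and lie in the image of $Q$. So the configurations are eventually $\delta$-crystalline, which is a contradiction.
\end{proof}

\section{Energy minimization on a toric grid}\label{sec:grid}

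We return to the energy \eqref{eq:W}. In this section $n_1$ and $n_2$ are even, and we write $\log^+x=\max(0,\log x)$ and
\[
\gamma_t=4t^2\big(1-e^{-tn_1/2}\big)\big(1-e^{-tn_2/2}\big),\qquad \Lambda_t=\log^+\frac{\rho}{\max(t,\rho)^2}.
\]

\begin{thm}\label{thm:energy}
Let $0<t\le1$.
\begin{enumerate}
\item[(a)] Every configuration $X$ of density $\rho$ has $W_t(X)\ge\gamma_t(\kappa\Lambda_t-C)$.
\item[(b)] Suppose that $k\ge3$ and $F_k\ge1/\rho$, that $2F_k$ divides $n_1$, and that $\rho n_2$ is an even integer. If $t\ge\rho$, then some configuration of density $\rho$ has $W_t(X)\le\gamma_t(\kappa\Lambda_t+C)$. If $\rho=1/F_k$, then $X=\Phi_k$ satisfies this inequality for all $t\in(0,1]$.
\end{enumerate}
\end{thm}

We extend $X$ periodically to $\Z^2$. We call it $\delta$-crystalline at $(z,\eta)$ if its image under $(x,y)\mapsto(\rho\eta(x-x_z),(y-y_z)/\eta)$ is close to a golden lattice in the sense of Section \ref{sec:bounds}.

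\begin{thm}\label{thm:crystal}
Let $\rho\le t\le\sqrt\rho$, and suppose that $W_t(X)\le\gamma_t(\kappa\Lambda_t+\Delta)$ with $\Delta\ge0$. Then, for every $\delta>0$,
\[
\frac1m\sum_{z\in X}\int_{t/\rho}^{1/t}\mathbf 1\big[X\text{ is not $\delta$-crystalline at }(z,\eta)\big]\,\frac{d\eta}{\eta}\ \le\ C(\delta)(1+\Delta).
\]
\end{thm}

The whole range of integration has measure $\Lambda_t$. On the grids of Theorem \ref{thm:energy}(b), every optimal configuration is therefore $\delta$-crystalline at all but a fraction $C(\delta)/\Lambda_t$ of the pairs $(z,\eta)$.

\subsection{The lower bound}

Let $\hat X(\vartheta)=\frac1n\sum_{z\in X}e^{-i\vartheta\cdot z}$, where $\vartheta_j$ runs over the multiples of $2\pi/n_j$. We put
\[
s_t(x)=4\sinh^2\frac t2+4\sin^2\frac x2,\qquad \Sigma_t(X)=\sum_{\vartheta\ne0}\frac{|\hat X(\vartheta)|^2}{s_t(\vartheta_1)s_t(\vartheta_2)}.
\]
On $\Z$, the function $e^{-t|x|}$ has Fourier transform $2\sinh t/s_t$. On the cycle $\Z_{n_j}$, the transform of $e^{-td}$ at $2\pi l/n_j$ has the additional factor $1-(-1)^le^{-tn_j/2}$. Hence
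\begin{equation}\label{eq:fourier}
W_t(X)\ge\gamma_t\,\frac{\sinh^2t}{t^2}\,\Sigma_t(X)\ge0,
\end{equation}
with equality in the first inequality if $X$ is invariant under the translations $(n_1/2,0)$ and $(0,n_2/2)$.

For integers $L_1,L_2\ge2$, a \emph{window} is a rectangle of size $L_1\times L_2$ with integer corners. We keep the points of $X$ in its interior, and map the window to $Q$ with $\lambda=\rho L_1L_2$ by scaling the two axes. If $\lambda\ge1$, we let $\bar\Xi(L_1,L_2)\ge0$ be the average of $\Xi$ over all positions of the window. Otherwise we set $\bar\Xi=0$.

\begin{lem}\label{lem:windows}
Let $\rho\le t\le\sqrt\rho$, and let $L_1,L_2\ge2$ be independent random integers, with probabilities proportional to $L^2e^{-tL}$. Then
\[
\Sigma_t(X)\ge\kappa\Lambda_t-C+c\,\mathbb E\,\bar\Xi(L_1,L_2).
\]
\end{lem}

\begin{proof}
Let $q=e^{-t}$. Let $\operatorname{Var}(w,h)$ be the mean of $(|X\cap B|-\rho wh)^2$ over all blocks $B$ of $w\times h$ sites. Since $q^{|x|}=(1-q)^2\sum_{w\ge1}q^{w-1}\max(w-|x|,0)$, we have
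\[
4\sinh^2t\cdot\Sigma_t(X)=(1-q)^4\sum_{w,h\ge1}q^{w+h-2}\operatorname{Var}(w,h).
\]
Next, $q^{w-1}=(1-q)^2\sum_{L>w}(L-w)q^{L-2}$, and $L-w$ is the number of intervals of $w$ sites among the $L-1$ interior sites of a side of a window.

In a window with lower left corner at the origin, consider the $L_1\times L_2$ matrix with entries $|X\cap([1,i]\times[1,j])|-\rho ij$, where $0\le i<L_1$ and $0\le j<L_2$. Let $e$ be the mean square of its entries after its rows and columns have been centred. Then the sum of $(|X\cap B|-\rho|B|)^2$ over all blocks in the interior of the window equals $L_1^2L_2^2\,e$. With $\bar e$ the average of $e$ over all positions, we obtain
\[
4\sinh^2t\cdot\Sigma_t(X)=(1-q)^8\sum_{L_1,L_2\ge2}L_1^2L_2^2\,q^{L_1+L_2-4}\,\bar e .
\]
As $(1-q)^4\sum_{L\ge2}L^2q^{L-2}=2t(1+O(t))$, this says that $\Sigma_t(X)=(1+O(t))\,\mathbb E\,\bar e$, where the factor is bounded away from zero.

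On the cell $[i,i+1)\times[j,j+1)$, the function $D$ differs from the matrix entry by $\rho(ij-xy)$. Up to functions of one variable, this difference has mean zero on every cell and mean square at most $\rho^2(L_1^2+L_2^2)$. Hence $\cD\le e+\rho^2(L_1^2+L_2^2)$. The average number of points in a window is at most $\lambda$, so the definition of $\Xi$ gives
\[
\bar e\ge\kappa\log(\rho L_1L_2)-2C_0+\bar\Xi-\rho^2(L_1^2+L_2^2).
\]
This holds trivially if $\lambda<1$. The lemma follows, because $\mathbb E\log L_j=\log(1/t)+O(1)$, $\rho^2\,\mathbb EL_j^2=O(\rho^2/t^2)=O(1)$ and $t\Lambda_t=O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}(a)]
By \eqref{eq:fourier} it is enough to show that $\Sigma_t(X)\ge\kappa\Lambda_t-C$. For $\rho\le t\le\sqrt\rho$ this follows from Lemma \ref{lem:windows}. For $t>\sqrt\rho$ we have $\Lambda_t=0$. For $t<\rho$ we have $\Sigma_t\ge\Sigma_\rho$ and $\Lambda_t=\Lambda_\rho$.
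\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crystal}]
By \eqref{eq:fourier} and Lemma \ref{lem:windows} we have $\mathbb E\,\bar\Xi\le C(1+\Delta)$. With probability at least $c$, both $L_1$ and $L_2$ lie in $[2/t,4/t]$. So there is such a pair with $\bar\Xi(L_1,L_2)\le C(1+\Delta)$, and it has $\lambda\ge1$. We apply Theorem \ref{thm:stable} to every window of this size. The heights in $[1,\lambda]$ correspond to the heights in $[1/(\rho L_1),L_2]\supseteq[t/\rho,1/t]$ on the grid. If the configuration in a window is $\delta$-crystalline at a pair, then so is $X$. Every particle lies in the interior of $(L_1-1)(L_2-1)\ge\lambda/(4\rho)$ windows, so averaging over the positions gives the result.
\end{proof}

\subsection{Comparison with Fibonacci lattices}

The sum that appears below is evaluated by grouping its terms according to the ideals of $\Z[\ph]$, as is usual for sums of this type; compare \cite{HN}. We use that $\Z[\ph]$ is a principal ideal domain with units $\pm\ph^i$, and that its Dedekind zeta function has the value $2\pi^4/(75\sqrt5)$ at $2$, see \cite{Zag}.

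\begin{proof}[Proof of Theorem \ref{thm:energy}(b)]
Write $F=F_k$ and $g=F_{k-1}$. For $0\le s<1$ let
\[
X_s=\big\{(x,y)\colon \{s+gx/F+\rho y\}<\rho\big\},
\]
where the inner braces denote the fractional part. This set has $\rho n_2$ points in every column, and it is invariant under $(n_1/2,0)$ and $(0,n_2/2)$. For $\rho=1/F$ it is a translate of $\Phi_k$. Since \eqref{eq:fourier} is an equality for $X_s$ and $t^2\Lambda_t=O(1)$, it suffices to bound the average of $\Sigma_t(X_s)$ over $s$ by $\kappa\Lambda_t+C$.

The Fourier series of the indicator function of $[0,\rho)$ shows that this average is
\[
\sum_{j\ne0}\frac{\sin^2(\pi j\rho)}{\pi^2j^2\,s_t(2\pi j\rho)\,s_t(2\pi jg/F)}
\le\sum_{j\ne0}\frac{\min\big(1,(2\pi j\rho/t)^2\big)}{4\pi^2j^2\,s_t(2\pi jg/F)} .
\]
The multiples of $F$ contribute nothing to the left side if $\rho=1/F$, and they contribute $O((Ft)^{-2})=O(1)$ if $t\ge\rho$. The other terms with $|j|>F/2$ contribute $O(F^{-2})\sum_{0<l<F}\sin^{-2}(\pi l/F)=O(1)$.

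Now let $0<|j|\le F/2$. Choose the integer $l$ such that $j'=lF-gj$ has $|j'|\le F/2$, and put $\xi=l+j\ph$. Then $j'\ne0$, and different $j$ give different $\xi$. Since $|g-F/\ph|=\ph^{-k}\le1/(2F)$, we have
\[
|F\bar\xi-j'|\le1/4,\qquad \xi=\sqrt5\,j+\bar\xi .
\]
So $|\xi|$ and $F|\bar\xi|$ are within constant factors of $|j|$ and $|j'|$, and the norm $\mathcal N=|\xi\bar\xi|$ satisfies
\[
\mathcal N=\frac{\sqrt5\,|jj'|}{F}\Big(1+O\Big(\frac1{|j|}+\frac1{|j'|}\Big)\Big).
\]
Put $J=\max(1,t/\rho)$ and $J'=\max(1,Ft)$, so that $\log^+(F/(JJ'))=\Lambda_t$ in both cases of the theorem. The term of index $j$ is then $5/(16\pi^4\mathcal N^2)$ times a factor, which is at most
\[
1+C\Big(\frac1{|j|}+\frac1{|j'|}+\frac{|j'|}{F}\Big).
\]
The factor is also at most $C|j|/J$ if $|j|<J$, and at most $C|j'|/J'$ if $|j'|<J'$.

Fix an ideal of norm $\mathcal N$. Along its generators $\pm\xi_0\ph^i$, the numbers $|j|$ and $|j'|$ are within constant factors of geometric progressions with ratios $\ph$ and $1/\ph$. So the error terms above, and the factors with $|j|<J$ or $|j'|<J'$, add up to $O(1)$. The generators with $|j|\ge J$ and $|j'|\ge J'$ have $cJ\le|\xi|\le CF\mathcal N/J'$, so there are at most $2(\Lambda_t+\log\mathcal N+C)/\log\ph$ of them. Summing over all ideals gives the bound
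\[
\frac{5}{16\pi^4}\cdot\frac{2\pi^4}{75\sqrt5}\cdot\frac{2\Lambda_t}{\log\ph}+C=\kappa\Lambda_t+C.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:cm}
Let $k\ge3$, and let $2F_k$ divide $n_1$ and $n_2$. Let $f(d)=\int_0^\infty e^{-td}\,d\mu(t)$ for a finite positive measure $\mu$. Then every configuration $X$ of density $1/F_k$ satisfies
\[
E_f(\Phi_k)\le E_f(X)+Cn\big(f(0)-2f(1)+f(2)\big).
\]
\end{cor}

\begin{proof}
For $t\le1$, Theorem \ref{thm:energy} gives $W_t(\Phi_k)-W_t(X)\le Ct^2$. For $t>1$ we have $W_t(\Phi_k)\le C$ and $W_t(X)\ge0$. In both cases the difference is at most $C(1-e^{-t})^2$, and we integrate this against $\mu$.
\end{proof}

As an example, take the softened inverse distance $f(d)=1/(d+a)$ with $n_1,n_2\ge a\ge\sqrt{F_k}$. By Theorem \ref{thm:energy}(a), $\int W_t(X)\,d\mu$ is at least $a^{-3}(c\log\min(a^2/F_k,F_k)-C)$, while the error per site in the corollary is $O(a^{-3})$. So the ratio between the value of this integral for $\Phi_k$ and its minimum tends to one if $k\to\infty$ and $a^2/F_k\to\infty$.

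\begin{rem}\label{rem:notexact}
Corollary \ref{cor:cm} is false without an error term. The lattice $\Phi_{14}$ has density $1/377$ and contains the vector $(13,-13)$, of length $26$. The perfect Lee code of radius $13$ \cite{GW} has density $1/365$ and minimum distance $27$. On a grid that carries both, any $m$ points of the code have lower energy than $\Phi_{14}$ for large $t$. The same happens for all large $k$. Indeed, $\Phi_k$ contains a vector of length $F_{\lfloor k/2\rfloor}+F_{\lceil k/2\rceil}$, whose square is less than $1.9F_k$ for large $k$, whereas perfect codes reach $(2-o(1))F_k$.
\end{rem}

\section{Consequences for the $L_2$-discrepancy}\label{sec:disc}

For $N$ points $X\subset[0,1)^2$ and a box $B$, let $\Delta(B)=|X\cap B|-N\operatorname{area}(B)$. The square of the \emph{anchored} discrepancy $L_2$ is the integral of $\Delta^2$ over all boxes $[0,x)\times[0,y)$. For the \emph{extreme} discrepancy $L_2^{\rm extr}$ one integrates over all boxes $[x,x')\times[y,y')$ in the square, and for the \emph{periodic} discrepancy $L_2^{\rm per}$ over all such boxes on the torus; see \cite{HKP}.

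\begin{thm}\label{thm:disc}
Every set of $N$ points in the unit square satisfies
\[
(L_2)^2\ge(L_2^{\rm extr})^2\ge\kappa\log N-C,\qquad (L_2^{\rm per})^2\ge4\kappa\log N-C .
\]
For $N=F_k$, the Fibonacci lattice attains the bounds for $L_2^{\rm extr}$ and $L_2^{\rm per}$ up to an additive constant, and some set of $N$ points has $L_2\le\sqrt{\kappa\log N}+O(\log\log N)$. In particular,
\[
\liminf_{N\to\infty}\ \inf_{|X|=N}\frac{L_2(X)}{\sqrt{\log N}}=\big(60\sqrt5\,\log\ph\big)^{-1/2}.
\]
\end{thm}

\begin{proof}
Let $D(x,y)=\Delta([0,x)\times[0,y))$, and write $D=\tilde D+g_1(x)+g_2(y)$, where $g_2(y)=\int D\,dx$ and $g_1(x)=\int D\,dy-\iint D$. The function $\tilde D$ has mean zero on all horizontal and vertical lines. Expanding the square in the definition of $L_2^{\rm extr}$ gives $L_2^{\rm extr}=\|\tilde D\|_2\le\|D\|_2$. After stretching the square to $Q$ with $\lambda=N$ we have $\|\tilde D\|_2^2=\cD(X)$. So the first bound is Theorem \ref{thm:bound}.

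Let $v(w,h)$ be the mean of $\Delta^2$ over all periodic boxes of size $w\times h$. Then $(L_2^{\rm per})^2=\iint v$, and the average of $(L_2^{\rm extr})^2$ over all translates of $X$ on the torus is $\iint(1-w)(1-h)v$. By Parseval's identity, $v$ is a nonnegative combination of products of the functions $w^2$ and $\sin^2(\pi jw)$ with the same functions of $h$. Each such function $\phi$ satisfies $\int_0^1(1-w)\phi\le\frac12\int_0^1\phi$. So the average is at most $\frac14(L_2^{\rm per})^2$, which gives the second bound.

Now let $N=F_k$ and $X=\{(j/N,\{jF_{k-1}/N\})\colon0\le j<N\}$. By \cite[Theorem 10]{HKP} we have $(L_2^{\rm extr})^2=\Sigma/(16N^2)+O(1)$ and $(L_2^{\rm per})^2=\Sigma/(4N^2)+O(1)$, where
\[
\Sigma=\sum_{j=1}^{N-1}\frac{1}{\sin^2(\pi j/N)\sin^2(\pi jF_{k-1}/N)}=\frac{4k}{75}F_{2k}+O(N^2)
\]
by \cite{HN}. Since $F_{2k}=\sqrt5N^2+O(1)$, this gives $\Sigma/(16N^2)=\kappa\log N+O(1)$.

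For the anchored discrepancy we move a few points of this lattice in order to cancel $g_1$ and $g_2$. Put $l=\log N$. A box of width or height $h$ has $|\Delta|\le C\log(2+Nh)$, because $F_{k-1}/F_k$ has bounded partial quotients \cite[Chapter 2, Section 3]{KN}. Hence $g_2=O(l)$ and $|g_2(y)-g_2(y')|\le C\log(2+N|y-y'|)$.

Divide $[l^{-2},1]$ at heights $y_1<y_2<\cdots$ into intervals of length about $l^5/N$. Let $\phi$ be an integer valued step function that vanishes on $[0,l^{-2})$ and on the last interval, and that is within one of $-g_2(y_i)$ on each other interval $[y_i,y_{i+1})$. Then $\|g_2+\phi\|_2=O(\log l)$. Using its level sets, write $\phi$ as a sum of terms $\pm\mathbf 1_{[y_i,y_j)}$ such that every $y$ lies in $O(l)$ of the intervals and every $y_i$ is an endpoint of $O(l)$ of them.

The strip $x<l^{-2}$ contains enough points within distance $O(l^3/N)$ above each $y_i$ to assign a different one to every endpoint. For a term $+\mathbf 1_{[y_i,y_j)}$ we move the point assigned to $y_j$ vertically to height $y_i$. For a term $-\mathbf 1_{[y_i,y_j)}$ we move the point assigned to $y_i$ vertically to height $y_j$. This changes $D$ by $O(l)$ everywhere, and by exactly $\phi(y)$ outside a set of area $O(l^{-2})$. We treat $g_1$ in the same way, with horizontal moves in the strip $y<l^{-2}$, which involve different points. The new set has $L_2\le\|\tilde D\|_2+O(\log l)$.
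\end{proof}

\section{Concluding remarks}

We have found the sharp leading term of the minimum energy for long-range potentials on a toric grid, and we have shown that the configurations that attain it are locally golden lattices. Two questions remain open.

The first is whether the Fibonacci lattices are exactly optimal for the periodic $L_2$-discrepancy, as conjectured in \cite{HO,BNR}. Our bounded error comes from the first and last few steps of each chain. There the steps of $\Phi_k$ have the ratios $F_j/F_{j+2}$ in place of $\ph^{-2}$, and Proposition \ref{prop:box} is not tight.

The second concerns the potential $1/d$ of \cite{BdK}. Its energy is not dominated by a long range of scales, so the error term in Theorem \ref{thm:energy} is too large to decide the individual cases listed there.

\end{document}
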